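\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathfrak X}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Pois}{\operatorname{Pois}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title{Universality of Poisson Brackets on Projective Spaces}
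\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Poisson structures on $\PP^n$ form a scheme over $\Q$ cut out by quadrics. We prove that, for $n$ large, any given affine scheme of finite type over $\Q$ occurs in it as an open piece, up to free parameters. Hence Poisson structures on projective spaces satisfy Murphy's law, and every variety over $\overline\Q$ is stably birational to an irreducible component of one of their parameter spaces. The same holds for quadratic Poisson structures on vector spaces.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Poisson structures on projective spaces are among the basic objects of holomorphic Poisson geometry. They are the same as unimodular quadratic Poisson brackets, and they arise as semiclassical limits of noncommutative projective spaces. The Jacobi identity defines a closed subscheme
\[
\Pois(\PP^n)\subset H^0(\PP^n,\wedge^2T\PP^n).
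\]
The problem of understanding its irreducible components and its local structure goes back to Bondal \cite{bondal} and Polishchuk \cite{polishchuk}. See \cite{pym} for a survey.

The components are completely known only for $n\leq3$. On $\PP^3$ there are six, all unirational, by the work of Cerveau and Lins Neto \cite{cln} and of Loray, Pereira and Touzet \cite{lpt}. In higher dimensions, components have been obtained from diagonal brackets \cite{lp} and from elliptic ones \cite{ps}. The closest work to ours is that of Matviichuk, Pym and Schedler \cite{mps}. They describe the moduli space near log symplectic structures with normal crossing polar divisor. It is singular there, its branches are governed by linear conditions and indexed by combinatorial diagrams, and they find forty components on $\PP^4$. For recent work on torus invariant deformations of diagonal brackets see \cite{lv}. As far as we know, it has remained open whether all components of $\Pois(\PP^n)$ are unirational, and whether their singularities are restricted in any way.

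We answer both questions. Apart from the field of definition, there is no restriction on either the singularity types or the stable birational types.

\begin{theorem*}
Let $B$ be a non-empty affine scheme of finite type over $\Q$. For every sufficiently large $n$, some open subscheme of $\Pois(\PP^n)$ is isomorphic to an open subscheme of $B\times\mathbb A^M$, for some $M$, which surjects onto $B$.
\end{theorem*}

In particular, these schemes satisfy Murphy's law in the sense of Vakil \cite{vakil}, in characteristic zero. They also have components that are not unirational, and components that are non-reduced with any prescribed multiplicity.

The paper consists of two sections and an appendix. The first section is general. In Subsection \ref{sec:quadratic} we fix our notation for quadratic Poisson structures. In Subsection \ref{sec:weights} we consider a structure $\pi$ invariant under a torus $T$. Its deformation complex is the direct sum of a weight zero part, which controls invariant deformations, and a complement. Splittings of this kind are used for homogeneity structures in \cite{cd,lpv}. In Subsection \ref{sec:twist} we show that adding to $\pi$ a general bivector on the Lie algebra of $T$ makes the complement exact in low degrees, while leaving the weight zero part unchanged. After this twist, all small deformations of $\pi$ are invariant up to a change of coordinates. The Koszul complex behind this is familiar from the cohomology of diagonal brackets \cite{monnier}.

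The second section contains the construction and its applications. In Subsections \ref{sec:torus} and \ref{sec:invariant} we build a torus for which the Jacobi identity of an invariant bracket reduces to a prescribed system of incidences between points and lines of a plane. The theorem is proved, in an equivariant form, in Subsection \ref{sec:main}, and its consequences are collected in Subsection \ref{sec:applications}. Incidence conditions are the source of universality in Mn\"ev's theorem \cite{mnev,lafforgue}. The elementary version that we need is recalled in Appendix \ref{app}. The strategy of finding pathologies on a torus fixed locus, and then transferring them to the ambient moduli space, was used by Jelisiejew \cite{jelisiejew} for Hilbert schemes of points.

Vector spaces, groups and schemes are over $\Q$, and a \emph{point} is a complex point unless a ring is specified. We use the Schouten bracket $[-,-]$ of multivector fields freely. Signs that play no role are written $\pm$.

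\section{Deformations of invariant Poisson brackets}

\subsection{Quadratic Poisson structures}\label{sec:quadratic}

Let $V$ be a vector space of dimension $N=n+1$, with fixed linear coordinates and Euler vector field $E$. We denote by
\[
\X^k=S^kV^*\otimes\wedge^kV
\]
the space of polynomial $k$-vector fields on $V$ that are invariant under homotheties. The Schouten bracket makes $\X^\bullet[1]$ a graded Lie algebra, and $\X^1$ is the Lie algebra of $\GL(V)$. The scheme of \emph{quadratic Poisson structures} is the closed subscheme $\Pois(V)\subset\X^2$ with equations $[\pi,\pi]=0$.

Let $\dv:\X^k\to\X^{k-1}$ be the divergence with respect to a constant volume form. It commutes with $\GL(V)$.

\begin{lemma}[see \cite{bondal,polishchuk}]\label{lem:cone}
The scheme $\Pois(\PP^n)$ is $\GL(V)$-equivariantly isomorphic to the closed subscheme of $\Pois(V)$ with equations $\dv\pi=0$.
\end{lemma}

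\begin{proof}
The Euler sequence identifies $H^0(\PP^n,\wedge^kT\PP^n)$ with $\X^k/E\wedge\X^{k-1}$, compatibly with the brackets. The divergence squares to zero, is a derivation of the bracket, and satisfies $\dv(E\wedge\alpha)+E\wedge\dv\alpha=N\alpha$ on $\X^\bullet$. So its kernel is a subalgebra complementary to $E\wedge\X^\bullet$, and maps isomorphically onto the quotient.
\end{proof}

\subsection{The invariant deformation complex}\label{sec:weights}

Let $T\subset\GL(V)$ be a torus of diagonal matrices containing the homotheties. Denote by $\Lambda$ its character lattice, by $\ft\subset\X^1$ its Lie algebra and by $Z$ its centralizer in $\GL(V)$. We write $|x|\in\Lambda$ for the weight of a coordinate $x$, so that $\partial_x$ has weight $-|x|$. We have a weight decomposition
\[
\X^k=\X^k_0\oplus\X^k_*,\qquad \X^k_*=\bigoplus_{\theta\neq0}\X^k_\theta ,
\]
and $\X^1_0$ is the Lie algebra of $Z$. Put $\Pois(V)^T=\Pois(V)\cap\X^2_0$. For a point $\pi$ of this scheme, the differential $d_\pi=[\pi,-]$ preserves all weights.

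\begin{definition}
A point $\pi$ of $\Pois(V)^T$ is \emph{non-resonant} if, for every $\theta\neq0$, the following complex is exact (over $\C$):
\begin{equation}\label{eq:nonres}
0\longrightarrow\X^1_\theta\xrightarrow{\ d_\pi\ }\X^2_\theta\xrightarrow{\ d_\pi\ }\X^3_\theta .
\end{equation}
\end{definition}

Only finitely many weights are involved. By semicontinuity, the non-resonant points form a $Z$-invariant open subscheme of $\Pois(V)^T$.

\begin{proposition}\label{prop:etale}
Let $\pi$ be non-resonant. Then the morphism
\[
\Phi:\GL(V)\times^Z\Pois(V)^T\longrightarrow\Pois(V),\qquad[h,\pi']\longmapsto h\cdot\pi',
\]
is \'etale at $[h,\pi]$ for every $h$. Moreover, the identity component of the stabilizer of $\pi$ is contained in $Z$.
\end{proposition}

\begin{proof}
The Lie algebra of the stabilizer is the kernel of $d_\pi$ on $\X^1$, which lies in $\X^1_0$ by (\ref{eq:nonres}). This proves the second claim.

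For the first one, we extend scalars to $\C$ and assume $h=1$. Let $(A,\fm)$ be a local Artinian $\C$-algebra. An $A$-point of the source lying over $[1,\pi]$ is uniquely of the form $[\exp\xi,\pi']$, where $\xi\in\X^1_*\otimes\fm$ and $\pi'$ is an $A$-point of $\Pois(V)^T$ lying over $\pi$. We have to show that $\Phi$ is bijective on such points.

Choose a complement $W$ of $d_\pi\X^1_*$ in $\X^2_*$. By (\ref{eq:nonres}), $d_\pi$ is injective on both $\X^1_*$ and $W$. By the formal inverse function theorem, every element of $\pi+\X^2\otimes\fm$ can be written uniquely as
\[
\exp(\xi)\cdot(\pi'+\gamma),\qquad \xi\in\X^1_*\otimes\fm,\quad\pi'\in\pi+\X^2_0\otimes\fm,\quad\gamma\in W\otimes\fm .
\]
Suppose that this element is Poisson. Then so is $\pi'+\gamma$, and the component of its Jacobi identity in $\X^3_*\otimes A$ reads
\[
2d_\pi\gamma=-2[\pi'-\pi,\gamma]-[\gamma,\gamma]_* .
\]
Let $\mathfrak a\subset\fm$ be the ideal generated by the coefficients of $\gamma$. The right hand side has coefficients in $\fm\mathfrak a$. As $d_\pi$ is injective on $W$, we get $\mathfrak a=\fm\mathfrak a$. Hence $\gamma=0$ and $\pi'$ is Poisson, as required.
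\end{proof}

\subsection{Twisting away the non-zero weights}\label{sec:twist}

An element $q\in\wedge^2\ft$ is a quadratic bivector field on $V$, and also a skew-symmetric form on $\Lambda$. For $\theta\in\Lambda$, let $q^\sharp(\theta)\in\ft$ be the contraction of $q$ with $\theta$. The Leibniz rule gives
\begin{equation}\label{eq:koszul}
[q,\alpha]=\pm\,q^\sharp(\theta)\wedge\alpha\qquad\text{for }\alpha\text{ of weight }\theta,
\end{equation}
with a sign depending at most on the degree of $\alpha$. Thus $q$ commutes with $\X^\bullet_0$, and $\pi\mapsto\pi+q$ is an automorphism of $\Pois(V)^T$.

Let $\delta\in\Lambda$ be the sum of the weights of the $N$ coordinates, and let $\ft_0\subset\ft$ be its kernel. We have $\dv q=\pm q^\sharp(\delta)$, so
\begin{equation}\label{eq:div}
\dv q=0\iff q\in\wedge^2\ft_0 .
\end{equation}

\begin{theorem}\label{thm:twist}
Assume that there are four coordinates whose weights are pairwise linearly independent in $\Lambda_\Q/\Q\delta$. Then, for every point $\pi$ of $\Pois(V)^T$, there is $q\in\wedge^2\ft_0$ such that $\pi+q$ is non-resonant.
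\end{theorem}

\begin{proof}
Let $\theta\neq0$ be a weight of $\X^\bullet$. It is trivial on the homotheties while $\delta$ is not, so $\theta$ is non-zero in $\Lambda_\Q/\Q\delta=\ft_0^*$. Hence, for at least three of the four given coordinates $x$, the linear function $q\mapsto q(\theta,|x|)$ on $\wedge^2\ft_0$ is non-zero. Choose $q$ outside the finitely many hyperplanes arising in this way. Then, for every such $\theta$,
\[
q^\sharp(\theta)=\sum_x\kappa_x\,x\partial_x
\]
with at least three $\kappa_x\neq0$.

The exterior product with this vector field, acting on all polynomial multivector fields, is the Koszul complex of the functions $\kappa_xx$. They generate an ideal of grade at least $3$, so the complex is exact in degrees $0$, $1$ and $2$. Take its weight $\theta$ part. Since $\X^0_\theta=0$, Formula (\ref{eq:koszul}) shows that (\ref{eq:nonres}) is exact for the Poisson structure $q$. So $q$ is non-resonant. By openness, so is $q+\varepsilon\pi$ for general $\varepsilon\in\Q^\times$, and then so is its multiple $\pi+\varepsilon^{-1}q$.
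\end{proof}

\begin{example}
Let $T$ be the full diagonal torus and $n\geq3$. Then $\X^2_0=\wedge^2\ft$. Theorem \ref{thm:twist} and Proposition \ref{prop:etale} recover the known fact that the diagonal brackets and their translates are dense in a component of $\Pois(\PP^n)$ (cf.~\cite{lp}).
\end{example}

\section{Universality and applications}

Fix a non-empty affine scheme $B$ of finite type over $\Q$, and a $3$-dimensional vector space $Y$. Lemma A in the appendix provides finite sets $I$, $J$, a set $R\subset I\times J$ of \emph{incident pairs}, and a $\PGL(Y)$-invariant open subset $\Omega\subset\PP(Y)^I\times\PP(Y^*)^J$, such that
\[
\mathcal R=\big\{([p_i],[\ell_j])\in\Omega:\ \ell_j(p_i)=0\text{ for }(i,j)\in R\big\}\cong\PGL(Y)\times B .
\]
We denote by $F$ the complement of $R$ in $I\times J$.

\subsection{The torus of an incidence structure}\label{sec:torus}

Let $V$ be the vector space with the following coordinates:
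\begin{itemize}
\item a basis $y_1,y_2,y_3$ of $Y$, so that $Y\subset V^*$;
\item $t_i,u_i,v_i$ for $i\in I$, and $w_j,z_j$ for $j\in J$;
\item $g_{ij}$ for $(i,j)\in F$;
\item for each coordinate $x$ among the $t_i,u_i,w_j$, a \emph{chain} of coordinates $a_{x,k},b_{x,k}$, $1\leq k\leq m(x)$, where the $m(x)$ are pairwise distinct positive integers;
\item possibly one more coordinate $s$.
\end{itemize}
We also put $a_{x,0}=x$. By lengthening the longest chain, and by including or omitting $s$, we can give $N=\dim V$ any sufficiently large value.

The three $y$'s are assigned a common weight $|y|$. Let $\Lambda$ be the lattice with basis $|y|,|t_i|,|v_i|,|z_j|,|b_{x,k}|$, together with $|s|$ if $s$ is present. The remaining weights are defined by
\begin{equation}\label{eq:weights}
\begin{aligned}
|u_i|&=|y|+|v_i|-|t_i|,&|w_j|&=2|z_j|-|y|,\\
|g_{ij}|&=2|z_j|-|t_i|,&|a_{x,k}|&=2|b_{x,k}|-|a_{x,k-1}|.
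\end{aligned}
\end{equation}
This defines a torus $T\subset\GL(V)$. It contains the homotheties, because the coefficients of every weight add up to $1$.

The torus $T$ satisfies the hypothesis of Theorem \ref{thm:twist}. Indeed, for each chain, the basis vector $|b_{x,m(x)}|$ has coefficient $3$ in $\delta$. There are more than four chains, so these vectors are pairwise independent modulo $\delta$.

The weights of the coordinates are pairwise distinct, except for those of $y_1,y_2,y_3$. Hence $Z$ is the product of $\GL(Y)$ and the torus that rescales the other coordinates. Its center $H\supset T$ rescales $Y$ by a scalar and every other coordinate independently. Weights with respect to $H$ will be called \emph{multidegrees}, and we write $[x]$ for the multidegree of a coordinate $x$.

In a monomial $x_1x_2\,\partial_{x_3}\wedge\partial_{x_4}$ we call $x_1,x_2$ the \emph{outputs} and $x_3,x_4$ the \emph{inputs}. The monomial is \emph{diagonal} if its multidegree is zero. The following bivectors are $T$-invariant:
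\begin{equation}\label{eq:terms}
\begin{aligned}
P_i&=v_i\,p_i\;\partial_{t_i}\wedge\partial_{u_i},&L_j&=z_j^2\;\partial_{\ell_j}\wedge\partial_{w_j},\\
C_{ij}&=c_{ij}\,v_i\,g_{ij}\;\partial_{u_i}\wedge\partial_{w_j},\quad&D_{ij}&=d_{ij}\,z_j^2\;\partial_{t_i}\wedge\partial_{g_{ij}},\\
K_{x,k}&=e_{x,k}\,b_{x,k}^2\;\partial_{a_{x,k-1}}\wedge\partial_{a_{x,k}}.
\end{aligned}
\end{equation}
Here $p_i\in Y$, $\ell_j\in Y^*$, $\partial_{\ell_j}=\sum_r\ell_j(y_r)\partial_{y_r}$, the $c_{ij},d_{ij},e_{x,k}$ are scalars, and $C_{ij},D_{ij}$ are defined for $(i,j)\in F$. Each expression in (\ref{eq:terms}) is the general bivector of its multidegree. So every $\pi\in\X^2_0$ has well defined components of these forms, and we denote their sum by $\pi_1$.

The multidegrees of the $P_i,L_j,C_{ij},K_{x,k}$ express successively $[u_i]$, $[w_j]$, $[g_{ij}]$, $[a_{x,k}]$ through the other coordinates, as in (\ref{eq:weights}). Therefore
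\begin{equation}\label{eq:basis}
\text{these multidegrees are a basis of the character lattice of }H/T.
\end{equation}

\begin{lemma}\label{lem:monomials}
Let $\mu$ be a $T$-invariant monomial which is not diagonal.
\begin{enumerate}
\item If $\mu$ involves $s$, or some $a_{x,k}$ or $b_{x,k}$ with $k\geq1$, then it is of type $K$.
\item Otherwise, if none of the $t_i,u_i,w_j$ is an output of $\mu$, then $\mu$ is of type $P$, $L$, $C$ or $D$, or it is a \emph{switch}
\[
g_{ij}\,g_{i'j'}\;\partial_{g_{ij'}}\wedge\partial_{g_{i'j}},\qquad i\neq i',\ j\neq j'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The inputs and the outputs have the same total weight. No input has the weight of an output, since otherwise $\mu$ would be diagonal.

(1) The last remark excludes $s$. Fix a chain that meets $\mu$, and let $k\geq1$ be maximal such that $a=a_{x,k}$ or $b=b_{x,k}$ occurs in $\mu$. Among the coordinates occurring in $\mu$, only $b$ and $a$ have weights involving $|b|$, with coefficients $1$ and $2$. So $b$ occurs twice on one side and $a$ once on the other. The two inputs are distinct, hence the output is $b^2$ and $a$ is an input. The other input has weight $2|b|-|a|$, so it is $a_{x,k-1}$.

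(2) Call \emph{$t$-part} of a weight its component in the span of the $|t_i|$. It equals $|t_i|$ for $t_i$, equals $-|t_i|$ for $u_i$ and $g_{ij}$, and vanishes for the coordinates of types $y,v,z,w$. None of these coordinates has a negative coefficient on a $|v_i|$ or a $|z_j|$. There are three cases.

Suppose that both outputs are of types $y,v,z$. If the inputs have non-zero $t$-parts, they are $t_i,u_i$ or $t_i,g_{ij}$, and we get type $P$ or $D$. Otherwise one input is some $w_j$, because $\mu$ is not diagonal. The total coefficient of $|y|$ is non-negative, so the other input lies in $Y$, and we get type $L$.

Suppose that the outputs are $g_{ij}$ and a coordinate $x$ of type $y$, $v$ or $z$. One input is then $u_i$ or some $g_{ij'}$. In the latter case $j'\neq j$, and the coefficient of $|z_{j'}|$ is at least $2$ for the inputs and at most $1$ for the outputs, which is impossible. In the former case the coefficient of $|v_i|$ forces $x=v_i$. The other input is then $w_j$, and we get type $C$.

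Finally, suppose that the outputs are $g_{ij},g_{i'j'}$. The inputs have $t$-parts $-|t_i|$ and $-|t_{i'}|$, and their weights involve no $|v|$. So both are of type $g$, and $\mu$ is a switch.
\end{proof}

\subsection{The invariant Poisson structures}\label{sec:invariant}

Let $\mathcal O\subset\X^2_0$ be the open subset where all the $p_i,\ell_j,c_{ij},e_{x,k}$ are non-zero and $([p_i],[\ell_j])\in\Omega$. No condition is imposed on the $d_{ij}$. We now compute the open subscheme
\[
\mathcal S=\Pois(V)^T\cap\mathcal O .
\]

\begin{proposition}\label{prop:jacobi}
Let $A$ be a local $\Q$-algebra and let $\pi$ be an $A$-point of $\mathcal O$. Then $[\pi,\pi]=0$ if and only if $\pi=\pi_1+q$ with $q\in\wedge^2\ft\otimes A$, and
\begin{equation}\label{eq:incidence}
\ell_j(p_i)=0\ \text{ for }(i,j)\in R,\qquad\ell_j(p_i)=c_{ij}d_{ij}\ \text{ for }(i,j)\in F.
\end{equation}
\end{proposition}

\begin{proof}
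The only coordinates occurring in (\ref{eq:terms}) both as inputs and as outputs are the $y$'s and the $g_{ij}$. So the Jacobiator of $\pi_1$ can be non-zero only on the triples $(t_i,u_i,w_j)$. On such a triple it equals
\[
v_iz_j^2\big(\ell_j(p_i)-c_{ij}d_{ij}\big),
\]
where the last term is absent for $(i,j)\in R$. Thus (\ref{eq:incidence}) is equivalent to $[\pi_1,\pi_1]=0$. Since $\wedge^2\ft$ commutes with $\X^\bullet_0$, it remains to prove that $[\pi,\pi]=0$ implies $\pi-\pi_1\in\wedge^2\ft\otimes A$. We do this in four steps.

\smallskip
\emph{Step 1: the $t_i,u_i,w_j$ are not outputs of non-diagonal terms.} Let $\nu$ be a component of $\pi$ of non-zero multidegree, not of type $K$. By Lemma \ref{lem:monomials}(1), it involves no chain coordinates. Let $x$ be one of the $t_i,u_i,w_j$, and consider the part of $[\pi,\pi]$ whose multidegree is the sum of those of $\nu$ and $K_{x,1}$. The $K$'s are the only components of $\pi$ whose multidegree involves a $[b]$, and each involves its own. So this part is $2[K_{x,1},\nu]$, and
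\[
0=[K_{x,1},\nu]=\pm\,e_{x,1}\,b_{x,1}^2\;\partial_{a_{x,1}}\wedge\frac{\partial\nu}{\partial x}.
\]
As $e_{x,1}$ is a unit, $\partial\nu/\partial x=0$. By Lemma \ref{lem:monomials}(2) we can now write
\[
\pi=\pi_0+\sigma+\pi_1,
\]
where $\pi_0$ has multidegree zero and $\sigma$ is a linear combination of switches.

\smallskip
\emph{Step 2: there are no switches.} Define an additive function $\deg$ on multidegrees by
\[
\deg[t_i]=\deg[w_j]=-1,\qquad\deg[a_{x,k}]=-1-\deg[a_{x,k-1}]\quad(k\geq1),
\]
and by $\deg=0$ on all other coordinates. Then $\pi_0+\sigma$ has degree $0$ and $\pi_1$ has degree $1$, so $[\pi_0+\sigma,\pi_1]=0$.

The multidegrees occurring in $\pi_0+\sigma$ involve only the $[g_{ij}]$, while those of the terms (\ref{eq:terms}) are pairwise distinct modulo the $[g_{ij}]$. Hence every homogeneous component of $\pi_0+\sigma$ commutes with every term (\ref{eq:terms}). The bracket of the switch in Lemma \ref{lem:monomials} with $C_{ij'}$ is
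\[
\pm\,c_{ij'}\,v_i\,g_{ij}\,g_{i'j'}\;\partial_{g_{i'j}}\wedge\partial_{u_i}\wedge\partial_{w_{j'}},
\]
and $c_{ij'}$ is a unit. Therefore $\sigma=0$, and $[\pi_0,\mu]=0$ for every term $\mu$ in (\ref{eq:terms}).

\smallskip
\emph{Step 3: $\pi_0\in\wedge^2\mathfrak h\otimes A$, where $\mathfrak h$ is the Lie algebra of $H$.} Let $\{-,-\}_0$ be the bracket of $\pi_0$. For a coordinate $x\notin Y$ we have $\{x,-\}_0=x\Delta_x$, where $\Delta_x$ is a linear vector field that preserves $Y$ and rescales every other coordinate. We must show that each $\Delta_x$ is scalar on $Y$, and that $\{Y,Y\}_0=0$.

Evaluate $[\pi_0,P_i]=0$ on $(t_i,u_i,f)$, where $f$ is a coordinate different from $t_i,u_i$. We get
\[
\{v_ip_i,f\}_0=v_ip_i\,(\Delta_{t_i}+\Delta_{u_i})(f),
\]
so $\{p_i,f\}_0$ is divisible by $p_i$.

Take $f=x\notin Y$. Then $p_i$ is an eigenvector of $\Delta_x$ unless $x\in\{t_i,u_i\}$. By Lemma A(1), the $p_i$ include two projective frames with disjoint sets of indices. So one frame consists of eigenvectors, and $\Delta_x$ is scalar on $Y$.

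Now take $f\in Y$. After a change of basis and a rescaling, one of the frames is $y_1,y_2,y_3,y_1+y_2+y_3$. Divisibility by the first three gives $\{y_r,y_{r'}\}_0=\rho_{rr'}y_ry_{r'}$. Then
\[
\{y_1+y_2+y_3,y_1\}_0=y_1(\rho_{21}y_2+\rho_{31}y_3)
\]
is divisible by $y_1+y_2+y_3$, which forces $\rho_{21}=\rho_{31}=0$. By symmetry $\rho_{23}=0$.

\smallskip
\emph{Step 4: $q:=\pi_0$ lies in $\wedge^2\ft\otimes A$.} Let $\theta_\mu$ be the multidegree of a term $\mu$. By (\ref{eq:basis}), we must show that $q^\sharp(\theta_\mu)=0$ for all $\mu$ of types $L,C,P,K$. Formula (\ref{eq:koszul}), applied to the torus $H$, gives
\[
q^\sharp(\theta_\mu)\wedge\mu=0,\qquad\text{and}\qquad\langle\theta_\mu,q^\sharp(\theta_\mu)\rangle=0
\]
holds by skew-symmetry.

For $\mu=L_j$, the first equation shows that $q^\sharp(\theta_\mu)$ is a multiple of $w_j\partial_{w_j}$. Here we use that $\sum_ry_r\partial_{y_r}\wedge\partial_{\ell_j}$ has a unit among its coefficients. The second equation then gives $q^\sharp(\theta_\mu)=0$.

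For $\mu$ of type $C$, $P$ or $K$, with inputs $x,x'$, the two equations give
\[
q^\sharp(\theta_\mu)=\lambda\,(x\partial_x-x'\partial_{x'}),\qquad\lambda\in A.
\]
Suppose that $\nu$ is a term with $q^\sharp(\theta_\nu)=0$ which has $x$ as an input and does not involve $x'$. Then
\[
\lambda=-\langle\theta_\nu,q^\sharp(\theta_\mu)\rangle=\langle\theta_\mu,q^\sharp(\theta_\nu)\rangle=0 .
\]
We apply this first to $C_{ij}$, with $\nu=L_j$. Next we apply it to $P_i$, with $\nu=C_{ij}$ for some $j$, which exists by Lemma A(2). Finally we apply it to $K_{x,1}$, with $\nu$ the term $P_i$ or $L_j$ having $x$ as an input, and inductively to $K_{x,k}$, with $\nu=K_{x,k-1}$. This concludes the proof.
\end{proof}

By Lemma A(3), the subscheme $\{1\}\times B\subset\mathcal R$ is represented by nowhere vanishing vectors $p_i(\beta)$, $\ell_j(\beta)$ depending regularly on $\beta\in B$. Let $\pi_\beta$ be the sum of the terms (\ref{eq:terms}) with these vectors and with
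\[
c_{ij}=e_{x,k}=1,\qquad d_{ij}=\ell_j(\beta)\big(p_i(\beta)\big).
\]

\begin{proposition}\label{prop:slice}
The following morphism is an isomorphism:
\[
Z/T\times B\times\wedge^2\ft\longrightarrow\mathcal S,\qquad(hT,\beta,q)\longmapsto h\cdot(\pi_\beta+q).
\]
\end{proposition}

\begin{proof}
It suffices to check bijectivity on points with values in a local $\Q$-algebra. By Proposition \ref{prop:jacobi}, such a point of $\mathcal S$ consists of an element $q$, a point of $\mathcal R$, vectors $p_i,\ell_j$ representing it, and units $c_{ij},e_{x,k}$. The $d_{ij}$ are then determined by (\ref{eq:incidence}). The group $Z$ fixes $q$, and acts on $\mathcal R\cong\PGL(Y)\times B$ through $Z/H=\PGL(Y)$. By (\ref{eq:basis}), $H/T$ acts simply transitively on the choices of the representing vectors and of the units.
\end{proof}

\subsection{The universality theorem}\label{sec:main}

It remains to pass from invariant structures to arbitrary ones. The distinct lengths of the chains will ensure that no finite quotient appears.

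\begin{lemma}\label{lem:rigid}
Let $\pi,\pi'$ be non-resonant points of $\mathcal S$, and let $h\in\GL(V_\C)$ satisfy $h\cdot\pi=\pi'$. Then $h\in Z$.
\end{lemma}

\begin{proof}
By Propositions \ref{prop:etale} and \ref{prop:slice}, the stabilizers of both $\pi$ and $\pi'$ have identity component $T$. So $h$ normalizes $T$. It therefore preserves $Y$, the only weight space of dimension $3$, and permutes the other coordinates up to scalars. Hence it carries the components of $\pi$ of non-zero multidegree to those of $\pi'$. For either structure, these are all the $P_i,L_j,C_{ij},K_{x,k}$ and some of the $D_{ij}$.

The coordinates $t_i,u_i,w_j$ are the inputs outside $Y$ of the components that involve $Y$. The $a_{x,k}$, $k\geq1$, are the remaining coordinates that occur as inputs and never as outputs. So $h$ preserves both sets. The components of type $K$ join these coordinates into disjoint paths, one of length $m(x)$ starting at each $x\in\{t_i,u_i,w_j\}$. The lengths are distinct, so $h$ fixes each $t_i,u_i,w_j,a_{x,k}$ up to a scalar.

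It follows that $h$ sends each of $P_i,L_j,C_{ij},K_{x,k}$ to the component of $\pi'$ with the same name. Looking at the outputs, we see that $h$ fixes up to scalars the $v_i,z_j,b_{x,k}$, and then the $g_{ij}$. Only $s$ is left, so $h\in Z$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $B$ be a non-empty affine scheme of finite type over $\Q$. For every sufficiently large $n$, there are a split torus $T\subset\GL_{n+1}$, an integer $m$, an open subscheme $U\subset B\times\mathbb A^m$ surjecting onto $B$, and a $\GL_{n+1}$-equivariant open immersion
\[
\GL_{n+1}/T\times U\hookrightarrow\Pois(\PP^n).
\]
The same holds, with a different $U$, for the scheme of all quadratic Poisson structures in $n+1$ variables.
\end{theorem}

\begin{proof}
Take $V$ and $T$ as above, with $\dim V=n+1$. Let $\widetilde U\subset B\times\wedge^2\ft$ be the open subscheme where $\pi_\beta+q$ is non-resonant, and put
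\[
U=\widetilde U\cap(B\times\wedge^2\ft_0).
\]
By Theorem \ref{thm:twist}, $U$ surjects onto $B$, and hence so does $\widetilde U$.

By Proposition \ref{prop:slice}, $\GL(V)/T\times\widetilde U$ is an open subscheme of the source of $\Phi$. The restriction
\[
\GL(V)/T\times\widetilde U\longrightarrow\Pois(V),\qquad(hT,\beta,q)\longmapsto h\cdot(\pi_\beta+q),
\]
is \'etale by Proposition \ref{prop:etale}, and injective on complex points by Lemma \ref{lem:rigid}. So it is an open immersion. This proves the statement for quadratic Poisson structures.

In each term (\ref{eq:terms}) the coefficient does not depend on the inputs, so $\dv\pi_\beta=0$. By (\ref{eq:div}), the equations $\dv\pi=0$ cut out exactly the closed subscheme $\GL(V)/T\times U$. We conclude by Lemma \ref{lem:cone}.
\end{proof}

The big cell of $\GL_{n+1}$ gives an open subset of $\GL_{n+1}/T$ isomorphic to the product of an affine space and a split torus. So Theorem \ref{thm:main} implies the theorem stated in the introduction.

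\subsection{Singularities and irreducible components}\label{sec:applications}

Following \cite{vakil}, two pointed schemes have the same \emph{singularity type} if they are connected by a chain of smooth pointed morphisms. Theorem \ref{thm:main} immediately gives the following.

\begin{corollary}[Murphy's law]
Every singularity type of finite type over $\Q$ occurs on $\Pois(\PP^n)$ for all sufficiently large $n$.
\end{corollary}

Since $\Pois(\PP^n)$ is defined over $\Q$, each of its complex components is defined over $\overline\Q$. This is the only constraint on their stable birational types.

\begin{corollary}\label{cor:components}
Let $X$ be an irreducible variety over $\overline\Q$ and let $k\geq1$. For all sufficiently large $n$, $\Pois(\PP^n)_{\overline\Q}$ has an irreducible component of multiplicity $k$ whose underlying variety is stably birational to $X$.
\end{corollary}

\begin{proof}
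Choose a model over a number field of a non-empty affine open subset of $X$, and regard it as a scheme $B_0$ over $\Q$. That open subset is a connected component of $(B_0)_{\overline\Q}$. Apply Theorem \ref{thm:main} to $B=B_0\times\operatorname{Spec}\Q[a]/(a^k)$, and use that $\GL_{n+1}/T$ is rational.
\end{proof}

For instance, if $X$ is a curve of positive genus, the component is not unirational. The same statements hold for quadratic Poisson structures. They also hold for non-zero Poisson structures up to scale, since a $\mathbb G_m$-torsor changes neither singularity types nor stable birational types.

\begin{example}
Take $B=\operatorname{Spec}\Q[a]/(a^k)$ with $k\geq2$. We obtain a component of $\Pois(\PP^n)$ whose general member has a first order deformation that extends modulo $\varepsilon^k$, but not modulo $\varepsilon^{k+1}$.
\end{example}

\begin{example}
Take $B=\operatorname{Spec}K$ for a number field $K$. We obtain a Galois orbit of components indexed by the embeddings of $K$ in $\overline\Q$. So every number field is the field of definition of a component, and $\operatorname{Gal}(\overline\Q/\Q)$ acts faithfully on the set of components of $\coprod_n\Pois(\PP^n)_{\overline\Q}$.
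\end{example}

\begin{remark}
The construction is explicit. With the shortest possible chains and $r=2|I|+|J|$, it uses
\[
3+3|I|+2|J|+|F|+r(r+1)
\]
coordinates. We have not tried to minimize this number. In particular, we do not determine the least $n$ for which a component fails to be unirational. Nor do we decide whether universality persists among log symplectic structures.
\end{remark}

\appendix

\section{Von Staudt constructions}\label{app}

Here we prove the version of von Staudt's algebra of throws that is used in the text. It is the elementary part of Mn\"ev's theorem \cite{mnev,lafforgue}. It is simpler than that theorem because marked points are allowed to coincide, and no non-incidence is prescribed. A \emph{frame} is a quadruple of points of a projective plane, no three of which are collinear.

\begin{lemmaA}
Let $B$ be a non-empty affine scheme of finite type over $\Q$, and let $\dim Y=3$. There are finite sets $I,J$, a subset $R\subset I\times J$, and a $\PGL(Y)$-invariant open subset $\Omega\subset\PP(Y)^I\times\PP(Y^*)^J$ with the following properties. The closed subscheme $\mathcal R\subset\Omega$ with equations $\ell_j(p_i)=0$, $(i,j)\in R$, is equivariantly isomorphic to $\PGL(Y)\times B$. Moreover:
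\begin{enumerate}
\item there are two disjoint quadruples in $I$ which index frames everywhere on $\Omega$;
\item for each $i\in I$ there is $j\in J$ with $(i,j)\notin R$;
\item on $\{1\}\times B$, all points and lines are represented by nowhere vanishing regular functions with values in $Y$ and $Y^*$.
\end{enumerate}
\end{lemmaA}

\begin{proof}
Clear denominators in the equations of $B$, move the negative terms to the other side, and introduce an unknown for every intermediate result. This presents $B$ by the constants $a_0=0$, $a_1=1$, unknowns $a_2,\dots,a_h$, and equations of the forms
\[
a_\alpha+a_\beta=a_\gamma,\qquad a_\alpha a_\beta=a_\gamma .
\]

Start with four marked points forming a frame. Their parameter space is $\PGL(Y)$. Using the group, we normalize them to be the points $(0,0)$ and $(1,1)$ of an affine plane with coordinates $(\xi,\eta)$, and the points at infinity of the two axes.

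We repeatedly mark the line through two marked points, or the common point of two marked lines, and put the two incidences in $R$. If the two given elements are distinct everywhere on the parameter scheme, the new element solves a linear system of constant rank two. So the scheme does not change. All the joins and intersections below are of this kind.

Mark the line at infinity, the diagonal $\xi=\eta$, and their common point $S$. For each $\alpha\geq2$, mark a point on the diagonal, subject to the open condition that it is not at infinity. It has the form $(a_\alpha,a_\alpha)$ and contributes a factor $\mathbb A^1$. Now, for all $\alpha,\beta\geq0$, mark successively:
\begin{itemize}
\item the lines $\xi=a_\alpha$ and $\eta=a_\alpha$, which join $(a_\alpha,a_\alpha)$ to the points at infinity of the axes;
\item their intersection points $(a_\alpha,a_\beta)$;
\item the line $\eta=\xi+a_\alpha$, which joins $(0,a_\alpha)$ to $S$;
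\item the line $\eta=a_\alpha\xi$, which joins $(0,0)$ to $(1,a_\alpha)$.
\end{itemize}
Mark also a second copy of the initial frame, by intersecting suitable pairs among the lines $\xi=0$, $\xi=1$, $\eta=0$, $\eta=1$. So far the parameter scheme is $\PGL(Y)\times\mathbb A^{h-1}$.

Finally, for each equation of $B$, require the point $(a_\beta,a_\gamma)$ to lie on the line $\eta=\xi+a_\alpha$ or $\eta=a_\alpha\xi$, according to the form of the equation. These incidences are exactly the equations of $B$. Let $\Omega$ be defined by the conditions that both quadruples are frames, and that the points chosen on the diagonal are off the marked line at infinity. Then $\mathcal R\cong\PGL(Y)\times B$, and (1) holds.

Property (2) holds because $B$ is non-empty and no point lies on both axes and on the line at infinity. Property (3) is clear from the formulas, since every marked element has a homogeneous coordinate that can be normalized to $1$.
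\end{proof}

\end{document}
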